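\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Ques}{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\bS}{\mathbf S}
\newcommand{\sE}{\mathsf E}
\newcommand{\sR}{\mathsf R}
\newcommand{\lCM}{\lambda_{\mathrm{CM}}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DF}{DF}
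\DeclareMathOperator{\Mab}{Mab}
\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[K-moduli beyond the anticanonical polarisation]{Projective moduli spaces of K-polystable pairs beyond the anticanonical polarisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct projective moduli spaces, with ample CM line bundle, of K-polystable polarised pairs $(X,B,L)$ of klt type for which $-(K_X+B)-\frac n{n+1}\mu L$ is big. Here $n$ is the dimension and $\mu$ is the slope. The constant $\frac n{n+1}$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Odaka \cite{Oda}, and independently Li--Wang--Xu \cite{LWX}, compactified the moduli space of K\"ahler--Einstein Fano manifolds to a proper algebraic space of K-polystable klt varieties. Through \cite{Jia,BX,ABHLX,BLX,Xu,CP,XZ,BHLX,LXZ}, this has grown into a projective moduli space of all K-polystable log Fano pairs. Recently Apsley \cite{Aps} proved projectivity for weighted K-stability as well. In these results the polarisation is the (log) anticanonical class, whereas the K-moduli conjecture is about arbitrary polarisations. Our purpose is to prove it for an explicit range of polarisations.

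A \emph{polarised pair} $(X,B,L)$ consists of a normal complex projective variety of dimension $n$, an effective $\Q$-divisor and an ample $\Q$-line bundle. It is \emph{of klt type} if $(X,B+B')$ is klt for some $B'\ge0$. We do not assume that $K_X+B$ is $\Q$-Cartier. Our condition is that
\begin{equation}\label{star}
-(K_X+B)-\frac n{n+1}\,\mu L\ \text{ is big},\qquad\text{where }\ \mu=\frac{-(K_X+B)\cdot L^{n-1}}{L^n}.
\end{equation}

\begin{Thm}[Algebro-geometric statement]\label{A}
The K-polystable polarised pairs of klt type which satisfy \eqref{star}, with fixed discrete invariants, are parametrised by a projective scheme on which the CM line bundle is ample. For every $n\ge2$, this becomes false if $\frac n{n+1}$ is replaced by any smaller constant.
\end{Thm}

The precise statements are Theorems \ref{main} and \ref{sharp}. There is no assumption of smoothability, of ampleness of $-(K_X+B)$, or on automorphism groups. The case $L=-(K_X+B)$ is the K-moduli theorem for log Fano pairs. To indicate the size of the range, a smooth cubic surface with a line $\ell$ satisfies \eqref{star} for $B=0$ and $L=-K_X+x\ell$ whenever $0\le x<3/5$.

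For constant scalar curvature K\"ahler (cscK) metrics we obtain the following.

\begin{Thm}[Differential geometric statement]\label{B}
Fix a Hilbert polynomial. The polarised cscK manifolds $(X,L)$ with this Hilbert polynomial which satisfy \eqref{star} with $B=0$ are parametrised by a quasi-projective scheme. It has a canonical projective compactification, whose boundary parametrises K-polystable polarised varieties of Fano type.
\end{Thm}

For general polarisations, the moduli of cscK manifolds exists as a complex space \cite{FS,DN}, and the cscK condition is very general when automorphism groups are discrete \cite{Der2}. Local wall-crossing in the polarisation is studied in \cite{ST}. Zhang--Zhou \cite[Problem 8.5]{ZZ} ask for projective moduli of cscK surfaces under a different numerical condition.

The class in \eqref{star} appears in Dervan's alpha invariant criterion \cite{Der1}, where it is assumed nef, and for toric manifolds in the work of Zhou--Zhu \cite{ZhZh}. We use it to express K-stability through a Ding type functional on an auxiliary log Fano pair. On divisorial valuations this gives the invariant of Dervan--Legendre \cite{DL}; see also \cite{BoJ}. Much of the strategy of the Fano case then becomes available, and we use the main theorems of \cite{LXZ} as tools.

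The obstacle is that our functional contains a restriction to a divisor, which is semicontinuous in the wrong direction under specialisation. The key technical result, Theorem \ref{compare}, shows that log discrepancies compensate for this loss. It rests on an extension lemma for twisted pluricanonical forms, modelled on the $L^{2/m}$ extension argument of Berndtsson--P\u aun \cite{BP}. Openness, separatedness, properness and ampleness are all derived from it. It includes a case of Odaka's CM minimisation conjecture; other cases are due to Hattori \cite{Hat}.

The theorem of \cite{Oda} also identifies the moduli space with a Gromov--Hausdorff compactification. We do not extend that part.

\section{Precise formulation of K-moduli}

We work over $\C$. We also apply our results over algebraic closures of finitely generated extensions of $\C$, which are abstractly isomorphic to $\C$. A divisor and its closure in a family are denoted by the same letter.

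Test configurations $(\cX,\cL)$ are normal, relatively ample and compactified over $\PP^1$. With $V=L^n$, put
\begin{equation}\label{DF}
\DF(\cX,\cL)=V^{-1}\cL^n\cdot\Big(K_{\cX/\PP^1}+B+\frac{n\mu}{n+1}\cL\Big).
\end{equation}
The pair is \emph{K-semistable} if $\DF\ge0$ always, and \emph{K-polystable} if moreover equality holds only for product configurations. Replacing $K_{\cX/\PP^1}$ by $K^{\log}_{\cX/\PP^1}=K_{\cX/\PP^1}+\cX_{0,\mathrm{red}}-\cX_0$ defines $\Mab(\cX,\cL)$. By \cite{BHJ}, we have $\Mab\le\DF$, with equality exactly when $\cX_0$ is reduced, and K-semistability is equivalent to $\Mab\ge0$. For a family with normal fibres over a projective curve, the expression \eqref{DF} is the degree of the CM $\Q$-line bundle $\lCM$.

Intersecting \eqref{star} with $L^{n-1}$ gives $\mu>0$. So \eqref{star} says that $-(K_X+B)-cL$ is $\Q$-effective for some rational $c>\frac{n\mu}{n+1}$. We rescale $L$ so that $c=1$. The condition then asks for a $\Q$-divisor $\Delta\ge0$ with
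\begin{equation}\label{aux}
K_X+B+\Delta\sim_\Q-L,\qquad d:=\frac{\Delta\cdot L^{n-1}}{V}=\mu-1<\frac1n .
\end{equation}
We call $\Delta$ an \emph{auxiliary divisor}, and we put $\theta=1-nd\in(0,1]$.

\begin{Def}
Fix positive integers $n,r$ and rational numbers $V>0$ and $0\le d<1/n$. Let $\cK=\cK(n,V,d,r)$ be the class of K-semistable polarised pairs of klt type, of dimension $n$ and with $L^n=V$, such that $rB$ is integral and \eqref{aux} holds for some $\Delta$ with $r\Delta$ integral.
\end{Def}

The divisor $\Delta$ is \emph{not} part of the data. A family over a seminormal base is a flat projective morphism with a relative $\Q$-polarisation and a well-defined family of cycles $rB$.

\begin{Thm}[Refined statement]\label{main}
The families of members of $\cK$ over seminormal bases are represented by a seminormal Artin stack $\cM$ of finite type, and the following hold.
\begin{enumerate}
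\item For each member and each auxiliary divisor, $(X,B+\Delta)$ is klt. In particular $X$ is of Fano type.
\item The stack $\cM$ has a good moduli space $M$ in the sense of \cite{Alp}. Its points correspond to the isomorphism classes of K-polystable members of $\cK$.
\item The space $M$ is a projective scheme, and $\lCM$ descends to an ample $\Q$-line bundle on it.
\end{enumerate}
\end{Thm}

\begin{Thm}[Optimality]\label{sharp}
Let $n\ge2$ and $c<\frac n{n+1}$. There is a family of K-polystable log smooth klt polarised pairs over a punctured curve, with $-(K_X+B)-c\mu L$ big, which has no normal projective limit after any finite base change.
\end{Thm}

\section{Proof of the main theorems}

\subsection{A Ding type functional}

Fix $(X,B,L)$ and an auxiliary divisor $\Delta=\sum a_iD_i$. Choose $m\ge2$ such that $mB$ and $m\Delta$ are integral and $mL=-m(K_X+B+\Delta)$ is very ample. Degrees $k,l$ are always multiples of $m$. Put $R_k=H^0(X,kL)$, $N_k=\dim R_k$ and $R=\bigoplus R_k$.

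A \emph{filtration} is a real function $F$ on the nonzero homogeneous elements of $R$ such that the sets $F^\lambda R_k=\{F\ge\lambda\}\cup\{0\}$ are subspaces, $F(fg)\ge F(f)+F(g)$, and $|F|=O(k)$ on $R_k$. The translate $F+c$ takes the value $F(f)+kc$ on $f\in R_k$. The total weight $\wt_F(W)$ of a subquotient $W$ is the sum of the jumping numbers of the induced filtration. It is additive in exact sequences and monotone in $F$. Recall that two filtrations of a vector space have a common adapted basis.

For a subvariety $Y$, let $S_Y(F)$ be the limit of $k^{-1}$ times the average weight on the image of $R_k\to H^0(Y,kL)$. Put $S=S_X$, $\Lambda(F)=\sup_{k,f}F(f)/k$ and $J=\Lambda-S$. Define
\[
\bS(F)=\theta S(F)+\sum_i\frac{na_i\,D_i\cdot L^{n-1}}V\,S_{D_i}(F).
\]
The coefficients add up to $1$, so
\begin{equation}\label{mono}
\bS(F+c)=\bS(F)+c,\qquad F\le F'\ \Longrightarrow\ \bS(F')-\bS(F)\ge\theta\big(S(F')-S(F)\big).
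\end{equation}
The \emph{approximants} of $F$ are the finitely generated filtrations generated by $\lfloor F\rfloor$ on one $R_k$. Their invariants $S_Y$ and $\Lambda$ converge to those of $F$ \cite{BlJ}.

Valuations are quasi-monomial, possibly trivial, and $A=A_{X,B+\Delta}$ is the log discrepancy. A valuation $v$ defines a filtration $F_v$, and we write $S(v)$ for $S(F_v)$, and so on. Put
\[
\beta(v)=A(v)-\bS(v),\qquad \delta=\inf_{v\text{ nontrivial}}A(v)/\bS(v).
\]
If $(X,B+\Delta)$ is klt, its alpha invariant is positive, so $\delta>0$.

Multiplying $R_{uk}$ by a section on which $v$ vanishes, we see that for rational $u\in(0,1)$
\begin{equation}\label{tail}
R_k\text{ has a subspace of dimension }(u^n+o(1))N_k\text{ on which }v\le uk\Lambda(v).
\end{equation}
In particular $S(v)\le\frac n{n+1}\Lambda(v)$, an inequality of K.~Fujita.

\begin{Lem}\label{formula}
Let $p$ be a positive multiple of $m$, and let $I_{p,k}=H^0(kL-p\Delta)\subset R_k$. Then
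\[
\bS(v)=\theta S(v)+\lim_{k\to\infty}\frac{\wt_v(R_k/I_{p,k})}{pN_k}.
\]
\end{Lem}

\begin{proof}
Filter $R_k/I_{p,k}$ by subquotients $Q_k(G)=H^0(kL-G)/H^0(kL-G-D_i)$, with $pa_i$ of them for each $i$. Multiplication by fixed general sections of $lL-G$ and $lL+G$, for $l\gg0$, gives injections $Q_{k-l}(0)\to Q_k(G)\to Q_{k+l}(0)$. They lower weights by at most a constant, and their cokernels have dimension $o(k^{n-1})$. Hence $\wt_vQ_k(G)/N_k\to nV^{-1}(D_i\cdot L^{n-1})S_{D_i}(v)$.
\end{proof}

\begin{Lem}\label{strict}
Let $F\le F'$, $0\ne g\in R_l$ and $\varepsilon\in\Q_{>0}$. For large divisible $j$ there is $0\ne h\in R_{\varepsilon jl}$ with
\[
F'(g^jh)-F(g^jh)\le jl(1+\varepsilon)^{n+1}\varepsilon^{-n}\big(S(F')-S(F)\big)+o(j).
\]
Consequently:
\begin{enumerate}
\item if $F_v\le F_w+c$, then $F_w+c\le F_v+2^{n+1}(S(w)+c-S(v))$;
\item if $F\le F_w+c$, $S(F)=S(w)+c$ and $F\le F_v+c'$, then $F_w+c\le F_v+c'$;
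\item $\bS$ is continuous on each simplicial cone of monomial valuations.
\end{enumerate}
\end{Lem}

\begin{proof}
The difference $\wt_{F'}-\wt_F$ on $g^jR_{\varepsilon jl}$ is at most the difference on $R_{(1+\varepsilon)jl}$. Average over a common adapted basis of this subspace. For (1) take $\varepsilon=1$. For (2) let $j\to\infty$ and then $\varepsilon\to0$. For (3), if $v_i\to v$ in a cone, then $v_i\ge(1-o(1))v$. Now use (1) and the continuity of $S$ \cite[\S2]{BLX}.
\end{proof}

Suppose that $(X,B+\Delta)$ is klt. A \emph{complement} is an effective $\Gamma\sim_\Q L$ such that $(X,B+\Delta+\Gamma)$ is lc. Following the log canonical slope of \cite{XZ}, put
\[
\gamma(F)=\sup\big\{F(f)/k\ :\ f\in R_k,\ (X,B+\Delta+\tfrac1k\dv f)\text{ is klt}\big\}.
\]
Clearly $F\le F_w+c$ implies $\gamma(F)\le A(w)+c$. Our Ding type functional is $\gamma-\bS$.

\begin{Lem}\label{support}
There are $w$ and $c$ with $F\le F_w+c$ and $A(w)+c=\gamma(F)$. If $F$ is finitely generated and $\Z$-valued, and we allow an arbitrarily small error in this equality, then $w$ can be taken trivial or a divisorial lc place of a complement. In both cases, if a torus $T$ preserves all the data, $w$ can be taken $T$-invariant.
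\end{Lem}

\begin{proof}
If $\gamma(F)=\Lambda(F)$, take $w$ trivial. Otherwise let $\mathfrak a^\lambda_k$ be the base ideal of $F^{k\lambda}R_k$, and let $\gamma(F)\le\lambda<\Lambda(F)$. Then $\lct(X,B+\Delta;\mathfrak a^\lambda_\bullet)\le1$. Indeed, otherwise a general $f\in F^{k\lambda}R_k$ gives a klt pair, and so does a high power of $f$ times a section of slope greater than $\lambda$. This contradicts the definition of $\gamma$.

By \cite[Theorem 1.1]{Xu}, some valuation $w$ computes this threshold. The function $x\mapsto w(\mathfrak a^x_\bullet)$ is convex, vanishes for $x\ll0$, and is at least $A(w)>0$ at $\lambda$. Rescale $w$ so that $1$ is a subgradient at $\lambda$. Then $w(\mathfrak a^x_\bullet)\ge A(w)+x-\lambda$, which means $F\le F_w+\lambda-A(w)$.

For the first claim take $\lambda=\gamma(F)$. In the equivariant case, replace $w$ by the push-forward of its Gauss extension under the action $T\times X\to X$. This keeps the values on invariant ideals and does not increase $A$. For the second claim take $\lambda$ rational. Then $\mathfrak a^\lambda_\bullet$ is finitely generated, and we choose $w$ on an equivariant log resolution of one $\mathfrak a^\lambda_k$. General members of $F^{k\lambda}R_k$ and of $R_k$ provide the complement.
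\end{proof}

\subsection{The valuative criterion}

\begin{Thm}\label{criterion}
Let $(X,B,L)$ be of klt type and let $\Delta$ be any auxiliary divisor. Then $(X,B,L)$ is K-semistable if and only if $(X,B+\Delta)$ is klt and $\delta\ge1$. Moreover, if $(X,B+\Delta)$ is klt and $\delta<1$, then $\delta$ is the infimum of $A/\bS$ over divisorial lc places of complements.
\end{Thm}

\begin{proof}
Let $(\cX,\cL)$ be a test configuration with filtration $F$ and central fibre $\sum b_jE_j$. Let $v_j$ be the restriction of $b_j^{-1}\ord_{E_j}$ to $X$, and let $b_jc_j$ be the coefficient of $E_j$ in $\cL-L$. By \cite{BHJ}, $F$ is the integer part of $\min_j(F_{v_j}+c_j)$, and
\begin{gather*}
K^{\log}_{\cX/\PP^1}+B+\Delta+\cL\sim_\Q\sum b_j(A(v_j)+c_j)E_j,\\
\cL^{n+1}=(n+1)VS(F),\qquad \cL^n\cdot D_i=n(L^{n-1}\cdot D_i)S_{D_i}(F).
\end{gather*}
The numbers $m_j=b_jE_j\cdot\cL^n/V$ are positive with sum $1$. Since $\frac{n\mu}{n+1}=1-\frac\theta{n+1}$, we get from \eqref{mono}
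\begin{equation}\label{Mab}
\Mab(\cX,\cL)=\sum m_j\big(A(v_j)+c_j\big)-\bS(F)\ge\sum m_j\Big(\beta(v_j)+\theta\big(S(v_j)+c_j-S(F)\big)\Big).
\end{equation}
This proves the ``if'' part.

Next suppose that $(X,B+\Delta)$ is klt and $A(v)<\delta'\bS(v)$ with $\delta'\le1$. Apply Lemma \ref{support} to a close approximant $F$ of $F_v$. We have $c\ge0$ because $F\ge0$. Hence
\[
A(w)-\delta'\bS(w)\le A(w)+c-\delta'\bS(F),
\]
which is negative because $\gamma(F)\le A(v)$. This proves the last assertion. For a divisorial lc place $w$ of a complement, $\gr_wR$ is finitely generated by \cite{BCHM}. So $w$ defines a test configuration with integral central fibre \cite{Fuj}, and $\DF=\beta(w)$ by \eqref{Mab}. Thus $\delta<1$ implies K-instability.

It remains to destabilise $(X,B,L)$ when $A(v)\le0$ for some divisorial $v$. We use a Fujita approximation; compare \cite{Li2,Tru}. By \cite{BCHM} there is a small modification $X'\to X$ on which $-(K+B)$ is $\Q$-Cartier and relatively ample. Then $(X',B)$ is klt, $\Delta$ is $\Q$-Cartier on $X'$, and $A_{X',B}(v)\le v(\Delta)$. For small rational $t>0$, the class
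\[
L_t=L-t(K_{X'}+B)=(1+t)L+t\Delta
\]
is ample. Take the test configuration of $(X',L_t)$ given by a close approximant of $F_v+1$. Pull it back to an equivariant log resolution $(\cY,\cL_t)$ on which the Gauss extension of $v$ is a divisor. Then $\cL_t$ is nef. Considering the sections which vanish along $t\Delta$, we see that $y=\cL_t^{n+1}$ satisfies
\[
\frac y{n+1}\ge L_t^n+(1+t)^nV\big((1+t)S(v)+tv(\Delta)\big)-t^2 .
\]

Let $B_\cY$ be the positive horizontal part of the crepant pull-back of $B$. By \cite{BCHM}, $\cL_t+t(K^{\log}_{\cY/\PP^1}+B_\cY)$ has a relative ample model $(\cX,\cL)$. This is a test configuration of $(X,L)$. Its filtration lies between the trivial one translated by $1$ and $F_v+1+tv(\Delta)$. So $\cL$ is nef, and $x=\cL^{n+1}$ satisfies $0<x\le(n+1)V(1+S(v)+tv(\Delta))$. The Khovanskii--Teissier inequality gives
\[
tV\Mab(\cX,\cL)=\Big(1+\frac{tn\mu}{n+1}\Big)x-\cL^n\cdot\cL_t\le\Big(1+\frac{tn\mu}{n+1}\Big)x-x^{\frac n{n+1}}y^{\frac1{n+1}}.
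\]
Since $L_t^n=V(1+tn\mu)+O(t^2)$, we have
\[
y-\Big(1+\frac{tn\mu}{n+1}\Big)^{n+1}x\ge(n+1)V\theta S(v)\,t-O(t^2).
\]
Hence $\Mab(\cX,\cL)<0$ for small $t$.
\end{proof}

\subsection{Minimising valuations}

From now on a \emph{triple} is a log Fano pair $(X,B+\Delta)$ together with the decomposition of its boundary, such that \eqref{aux} holds for $L=-(K_X+B+\Delta)$. This subsection adapts arguments of \cite{BLX,LXZ,XZ} to $\bS$.

\begin{Prop}\label{finite}
Consider a finite type family of triples. There are finitely many simplicial cones $C_j$, each with functions $A,S,\bS$, and constructible subsets $U_j$ of the base, with the following properties.
\begin{enumerate}
\item Over each geometric point of $U_j$, the cone $C_j$ and its functions are realised by a cone of monomial valuations on the fibre.
\item Each divisorial lc place of a complement on a fibre lies in such a realisation.
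\end{enumerate}
For a single triple with a torus action, the same holds with invariant valuations. In particular, $\min\{\delta,1\}$ is constructible, and $\delta$ is attained if $\delta<1$.
\end{Prop}

\begin{proof}
By boundedness of complements (\cite{Bir}, \cite[\S3]{BLX}), there is a uniform $N$ such that each divisorial lc place $v$ of a complement is an lc place of a complement $\frac1N\dv g$ with $g\in R_N$. Let $\mathfrak b$ be the base ideal of $W=F_v^{NA(v)}R_N$. Then $(X,B+\Delta+\mathfrak b^{1/N})$ is lc with $v$ as an lc place, and $W$ is invariant if $v$ is.

The (invariant) subspaces $W$ for which this pair is lc form a finite type family. After stratification and \'etale covers, they have fibrewise (equivariant) log resolutions $\pi\colon Y\to X$ whose strata have irreducible fibres. Their lc places form the cones $C_j$, and $A$ is constant in each family. By Lemmas \ref{formula} and \ref{strict}(3), it remains to show that $h^0(k\pi^*L-G)$ is constant. Here $G\ge0$ is an integral divisor supported on $\pi_*^{-1}\Delta$ and on one toroidal lc place $E$, which we may assume lies on $Y$.

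Write $\mathfrak b\mathcal O_Y=\mathcal O_Y(-\Phi)$ and $K_Y+\Gamma=\pi^*(K_X+B+\Delta)+\frac{1-\varepsilon}N\Phi$. Decompose $\Gamma=\Gamma^+-\Gamma^-$. For small $\varepsilon>0$, the coefficients of $\Gamma^+$ are less than $1$, its support contains that of $G$, and $\Gamma^-$ is exceptional. Also $-(K_Y+\Gamma)$ is semiample and big. For large divisible $q$, let $H$ be a general member of $|-q(K_Y+\Gamma)+k\pi^*L|$. Then
\[
q\big(K_Y+\Gamma^+-\tfrac1qG+\tfrac1qH\big)\sim k\pi^*L-G+q\Gamma^-,
\]
and $q\Gamma^-$ does not affect $h^0$. Log plurigenera of log smooth klt families with big boundary are constant \cite[Theorem 1.8]{HMX}, so we are done.
\end{proof}

A $\Z$-valued divisorial valuation $v$ is \emph{special} if $\gr_vR$ is finitely generated and the resulting degeneration of $(X,B+\Delta)$ is klt.

\begin{Prop}\label{special}
Suppose $\delta\le1$. Let $v$ be a nontrivial valuation in a simplicial cone, with $A(v)=\delta\bS(v)$. Then $v$ is a limit in this cone of multiples of special valuations which satisfy the same equality. If $v$ is divisorial and $\Z$-valued, it is special.
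\end{Prop}

\begin{proof}
After toroidal blow-ups, $v$ lies in the interior of a cone $C$, on a log smooth model $Y$, whose dimension is the rational rank of $v$.

Let $0\le D\sim_\Q L$. Take a rational $0<\varepsilon<2^{-n-1}\delta\theta$ such that $(X,B+\Delta+\varepsilon D)$ is klt. Apply Lemma \ref{support} to $F_v$ on this log Fano pair. We obtain $F_v\le F_w+c$ on $R$, with $c\ge0$, such that the supremum of $v(\varepsilon D+\Gamma)-A(v)$ over the klt complements $\Gamma$ of this pair equals
\[
A(w)+c-A(v)-\varepsilon\big(w(D)+c-v(D)\big).
\]
By \eqref{mono} and Lemma \ref{strict}(1), this is at least $(\delta\theta-2^{n+1}\varepsilon)(S(w)+c-S(v))\ge0$. So $A_\Gamma(v)$ can be made arbitrarily small, where $A_\Gamma=A_{X,B+\Delta+\varepsilon D+\Gamma}$.

We now argue as in \cite[\S3]{LXZ}. The functions $A_\Gamma$ are convex on $C$ and lie between $0$ and $A$. So they are uniformly Lipschitz near the ray through $v$. By Diophantine approximation \cite[Lemma 2.7]{LX}, $v$ is a positive combination of integral points, each arbitrarily close to a multiple of $v$. For suitable $\Gamma$, the corresponding divisors $E_i$ have arbitrarily small $A_\Gamma(E_i)$, and they can be extracted on a variety of Fano type. On such a variety, if a complement exists when the $E_i$ have coefficients uniformly close to $1$, then one exists when they have coefficient $1$ \cite[Lemma 3.2]{LXZ}. By convexity, $v$ is an lc place of a complement which contains $\varepsilon D$.

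Choose $D$ to contain a multiple of the image of a general ample divisor on $Y$. Then this complement is special in the sense of \cite{LXZ}. Its lc places include a neighbourhood of $v$ in $C$, because the coordinates of $v$ are rationally independent. By \cite[Theorem 4.2]{LXZ}, monomial lc places of special complements have finitely generated graded rings and klt degenerations.

Finally, choose finitely many elements whose initial forms generate $\gr_vR$ and the initial ideal of $\bigoplus_kI_{m,k}$. Their leading monomials on $Y$ do not change for $v'\in C$ near $v$. So $R_k$ and $I_{m,k}$ have bases of monomials in these elements which are adapted to all such $v'$. By Lemma \ref{formula}, $\bS$ is linear near $v$. The linear function $A-\delta\bS$ is nonnegative there and vanishes at $v$, so it vanishes near $v$.
\end{proof}

Let $T$ be a maximal torus of $\operatorname{Aut}(X,B,L)$, and choose $\Delta$ to be $T$-invariant by taking a weight vector. For an invariant $F$ and a real cocharacter $\xi$, the twist $F_\xi$ adds $\langle\alpha,\xi\rangle$ on the weight space of $\alpha$. Put $J_T(F)=\inf_\xi J(F_\xi)$. Directly from the definition,
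\begin{equation}\label{JT}
F\le F'\ \Longrightarrow\ J_T(F)\le J_T(F')+S(F')-S(F).
\end{equation}

\begin{Prop}\label{uniform}
If $(X,B,L)$ is K-polystable, there is $\varepsilon>0$ such that $\gamma(F)-\bS(F)\ge\varepsilon J_T(F)$ for every $T$-invariant filtration $F$.
\end{Prop}

\begin{proof}
By Lemma \ref{support} we have $\gamma-\bS\ge0$. For the canonical linearisation, twisting permutes the filtrations $F_w-A(w)$ with $w$ invariant \cite[\S3]{XZ}, so it preserves $\gamma$. It changes $\bS$ by a linear function of $\xi$, which must then be zero. The convex proper function $\xi\mapsto J(F_\xi)$ is the pointwise limit of the same functions for the approximants. So it suffices to treat finitely generated $F$.

Suppose the claim fails. After rational twists, translation and rescaling, Lemma \ref{support} gives $F_i\le F_{w_i}+c_i$ with
\[
\Lambda(F_i)=0,\quad S(F_i)\ge-2,\quad J_T(F_i)=1,\quad\beta(w_i)\to0,\quad S(w_i)+c_i-S(F_i)\to0 .
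\]
Here $w_i$ is trivial or an invariant divisorial lc place of a complement. Lemma \ref{strict} with $\varepsilon=\frac1{2n}$ gives $\Lambda(w_i)+(1+\frac1{2n})c_i\le o(1)$. On the other hand $\frac n{n+1}\Lambda(w_i)+c_i\ge-2$. So $\Lambda(w_i)$ is bounded, and hence so is $A(w_i)\le\beta(w_i)+\Lambda(w_i)$.

After passing to a subsequence, the $w_i$ correspond to a convergent sequence in one cone of Proposition \ref{finite}, and $\beta$ vanishes at the limit. Apply Proposition \ref{special} to this limit, in the realisation containing $w_i$. After scaling slightly, we obtain invariant $v_i\le w_i$, trivial or proportional to special valuations, with $\beta(v_i)=0$ and $S(w_i)-S(v_i)\to0$.

The associated test configurations are products by K-polystability. As $T$ is maximal, $J_T(F_{v_i})=0$. Now Lemma \ref{strict}(1) and \eqref{JT} give $J_T(F_i)\to0$, a contradiction.
\end{proof}

\subsection{Comparison with the special fibre}

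Let $f\colon(\cX,B+\Delta)\to C$ be a family of triples over a smooth curve with a point $0$ and a local parameter $t$. Put $\cL=-(K_{\cX/C}+B+\Delta)$ and
\[
\sE_{p,k}=f_*\mathcal O\big(\lfloor p(K_{\cX/C}+B)\rfloor+k\cL\big),\qquad\sR_k=\sE_{0,k}.
\]
For a section $\sigma$, the divisor $\dv\sigma$ includes the fractional part of $pB$. Thus $\dv\sigma+p\Delta\sim_\Q(k-p)\cL$ is $\Q$-Cartier.

Let $E_{p,k}$ be the fibre of $\sE_{p,k}$ at $0$. It is a subspace of the corresponding space of sections on $X_0$, and $E_{0,k}=R_k=H^0(X_0,kL)$. For $m\mid p$, let $s^p$ be the section with divisor $p\Delta$. Multiplication by $s^p$ identifies $\sE_{p,k+p}$ with $f_*\mathcal O(k\cL-p\Delta)$.

In each of three situations we define a number $b$ and a multiplicative filtration $F$ on $\bigoplus E_{p,k}$.
\begin{enumerate}
\item[(a)] We are given a geometrically irreducible divisorial valuation $v$ on the generic fibre. Put $b=\beta(v)$.
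\item[(b)] We are given a second family of triples $\cX'$ with the same generic fibre. Put $v=\ord_{X'_0}$, and let $b=\CM(\cX')-\CM(\cX)$ be the difference of the degrees of $\lCM$ at $0$.
\item[(c)] The curve $C$ is projective. Put $b=\deg\lCM$.
\end{enumerate}
In (a) and (b) we work near $0$, and put
\[
A(v)=A_{\cX,X_0+B+\Delta}(v),\qquad v(\sigma)=v(\dv\sigma+p\Delta)+pA(v)\quad\text{on }\sE_{p,k}.
\]
This is the order of $\sigma$ as a logarithmic pluricanonical form. On $E_{p,k}$, let $F$ be the maximum of $v$ over all lifts. It is attained, since $\sE_{p,k}$ has a basis which diagonalises $v$. In (c), $F$ is induced by the Harder--Narasimhan filtration of $\sE_{p,k}$, indexed by slopes.

In all three situations, for $m\mid p$,
\begin{equation}\label{b}
b=-\theta S(F)+\lim_{k\to\infty}\frac{\wt_F(E_{p,k+p})-\wt_F(R_k)}{pN_k}.
\end{equation}
In (a) this is Lemma \ref{formula}. In (c) total weights are degrees, and \eqref{b} follows from Riemann--Roch on $\cX$ and on $p\Delta$, because
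\[
V\deg\lCM=-\tfrac\theta{n+1}\cL^{n+1}-\cL^n\cdot\Delta .
\]
In (b) we have $\sE'_{p,k}=\{v\ge kA(v)\}$, so $\wt_F(E_{p,k})-kA(v)\dim E_{p,k}=\deg\sE'_{p,k}-\deg\sE_{p,k}$. We then apply the same computation to projective completions which agree away from $0$.

\begin{Lem}[Extension]\label{ext}
Let $p=1$ or let $p$ be a positive multiple of $m$. Let $\sigma\in E_{p,k}$ and $\tau_i\in E_{p_i,k_i}$ be nonzero, and let $x_i\in\Q_{\ge0}$ satisfy $\sum x_i(p_i,k_i)=(p-1,k)$. If $(X_0,B_0+\sum x_i\dv\tau_i-\dv\sigma)$ is sub-klt, then
\[
F(\sigma)\ge\sum x_iF(\tau_i).
\]
\end{Lem}

We refer to this as applying the lemma to $\sigma$ and $\prod\tau_i^{x_i}$.

\begin{proof}
In (a) and (b), choose lifts $\tilde\tau_i$ which attain $F(\tau_i)$. Represent $p(K_{\cX/C}+B)+k\cL$ by a $\Q$-divisor $G$ not containing $X_0$, so that sections are rational functions. Put $\Gamma=B+\sum x_i\dv\tilde\tau_i-G$. Then $K_\cX+\Gamma\sim_\Q0$ near $X_0$, and $\lfloor\Gamma\rfloor\ge-\lfloor G\rfloor$ by the assumption on $p$.

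On a log resolution $\pi\colon Y\to\cX$ write $K_Y+Y_0+\Gamma_Y=\pi^*(K_\cX+X_0+\Gamma)$, where $Y_0$ is the strict transform of $X_0$. Put $N=-\lfloor\Gamma_Y\rfloor$, so that $N-Y_0\sim_\Q K_Y+\{\Gamma_Y\}$. By Koll\'ar's theorem \cite[Chapter 10]{Kol2}, $R^1(f\pi)_*\mathcal O(N-Y_0)$ is torsion free. Multiplication by $t$ on it factors through $R^1(f\pi)_*\mathcal O(N)$. Hence every section of $N|_{Y_0}$ lifts to a section of $N$ near the special fibre.

The sub-klt assumption says that $\sigma$ is a section of $N|_{Y_0}$. Its lift $\tilde\sigma$ belongs to $\sE_{p,k}$, and
\[
\Big(\cX,\ X_0+B+\sum x_i\dv\tilde\tau_i-\dv\tilde\sigma\Big)
\]
is sub-lc. The log discrepancy of $v$ for this pair is $v(\tilde\sigma)-\sum x_iv(\tilde\tau_i)$. This proves (a) and (b).

In (c), let $g$ be the genus of $C$ and fix a point $z\ne0$. For large divisible $q$, the element $\tau_i^q$ lifts to a global section of $\sE_{qp_i,qk_i}(-(\lfloor qF(\tau_i)\rfloor-2g)z)$. Define $\Gamma$ using $\frac1q$ times the divisors of these lifts. Then $K_{\cX/C}+\Gamma\sim_\Q-a_qX_z$, where $a_q\to\sum x_iF(\tau_i)$.

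Write $K_Y+\Gamma'=\pi^*(K_\cX+\Gamma)$, so that $\Gamma'\le\Gamma_Y$. By the argument above, $\sigma$ lifts locally to the subsheaf $(f\pi)_*\mathcal O(-\lfloor\Gamma'\rfloor)$ of $\sE_{p,k}$. We have $-\lfloor\Gamma'\rfloor\sim_\Q K_{Y/C}+\{\Gamma'\}+a_qY_z$. So all slopes of this subsheaf are at least $a_q$, by Fujita--Kawamata semipositivity for klt pairs \cite[Chapter 2]{Vie}. (One makes $a_q$ integral by a cover of $C$ branched at general points.) Thus $F(\sigma)\ge a_q$.
\end{proof}

Write $\gamma=\gamma(F|_R)$. Let $m\mid p$ and $\sigma\in E_{p,k+p}$. Apply the lemma to $\sigma$ and $\sigma^{1-1/p}(\sigma s^p)^{1/p}g^{1/l}$, where $g\in R_l$ is as in the definition of $\gamma$. We get
\begin{equation}\label{excess}
F(\sigma)-F(\sigma s^p)-p\gamma\ge0 .
\end{equation}
With $I'_{p,k}=s^pE_{p,k+p}\subset R_k$, it follows that
\[
e_{p,k}:=\frac{\wt_F(E_{p,k+p})-\wt_F(I'_{p,k})-p\gamma\dim I'_{p,k}}{pN_k}\ge0 .
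\]

\begin{Thm}\label{compare}
Let $w,c$ be given on $X_0$ by Lemma \ref{support} for $F|_R$. For every positive multiple $p$ of $m$,
\[
b\ \ge\ \beta(w)+\theta\big(S(w)+c-S(F)\big)+\limsup_{k\to\infty}e_{p,k}.
\]
In \textup{(a)} and \textup{(b)} we also have $A(w)\le A(v)$. Hence, in these cases, if $\delta_0\le\min\{\delta(X_0),1\}$ is positive and $\kappa=\delta_0^{-1}-1$, then
\begin{equation}\label{kappa}
b+\kappa A(v)\ge0 .
\end{equation}
\end{Thm}

\begin{proof}
By \eqref{b},
\[
b=\gamma-\theta S(F)+\lim_k\Big(e_{p,k}-\frac{\wt_F(R_k/I'_{p,k})}{pN_k}\Big).
\]
We may bound the last weight from above by replacing $F$ with $F_w+c$. The subspace $I'_{p,k}$ has codimension $o(k^{n-1})$ in $I_{p,k}$, since $\Delta$ has the same degree on all fibres. By Lemma \ref{formula}, the limit superior of the last fraction is at most $\bS(w)-\theta S(w)+(1-\theta)c$. As $\gamma=A(w)+c$, the first inequality follows.

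In (a) and (b) we have $F\ge0$ on $R$, so $c\ge0$. Inversion of adjunction, applied to optimal lifts of the sections defining $\gamma$, gives $\gamma\le A(v)$. Thus $A(w)\le A(v)$. Finally $\beta(w)+\kappa A(w)\ge0$ by the definition of $\delta$.
\end{proof}

In situation (b), write $A(\cX,\cX')=A(v)$. It is the least number $a$ with $t^{ma}\sR_m\subset\sR'_m$. So it satisfies the triangle inequality, and it is multiplied by the ramification index under base change.

\begin{Lem}\label{modify}
Let $u$ be a special valuation on $X_0$ with degeneration $Y_0$. After a ramified base change, there is a model $\cX'$ with special fibre $Y_0$ such that $\CM(\cX')-\CM(\cX)=\beta(u)$ and $A(\cX,\cX')\le A(u)$.
\end{Lem}

\begin{proof}
Embed the family by a sufficiently divisible multiple $m\cL$. This gives a map $x$ from $C$ to a product of a Hilbert scheme and two Chow varieties. The degeneration is induced by a one-parameter subgroup $\rho$. For $N\gg0$, the map $\rho(s)x(z)$ is regular on the smooth surface $\{(s,t',z):t(z)=s^Nt'\}$, and it takes the value $[Y_0]$ along $s=0$.

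Away from $s=0$, the resulting family of triples is the pull-back of $\cX$. So its CM line bundle differs from the pulled back one by a multiple of $\{s=0\}$. Likewise $\frac1m\mathcal O(1)$ differs from the relative class $-(K+B+\Delta)$ by such a multiple. The restriction to $t'=0$ is the test configuration of $u$, so these multiples are $\beta(u)$ and $A(u)$.

Let $\cX'$ be the restriction to $t'=1$. The sections of $\mathcal O(1)$ on it are spanned by the $s^{-u(e_i)}e_i$, for a basis $e_i$ of $\sR_m$ adapted to $u$ on $X_0$. Thus $\sR_m\subset s^{-mA(u)}\sR'_m$.
\end{proof}

For $\Delta=0$ the next statement is due to Blum--Liu--Zhou \cite{BLZ}.

\begin{Cor}\label{preserve}
Let $X$ be a triple with $\delta\le1$. Let $v$ be special with $A(v)=\delta\bS(v)$, and let $Y_0$ be its degeneration. Then $\delta(Y_0)\ge\delta$.
\end{Cor}

\begin{proof}
Put $\kappa=\delta^{-1}-1$, so that $\beta(v)+\kappa A(v)=0$. If the claim fails, Propositions \ref{finite} and \ref{special} give a special $u$ on $Y_0$ with $\beta(u)+\kappa A(u)<0$. Apply Lemma \ref{modify} to the test configuration of $v$. We get a model $\cX'$ of the constant family $\cX$ with
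\[
\CM(\cX')-\CM(\cX)+\kappa A(\cX,\cX')\le N\big(\beta(v)+\kappa A(v)\big)+\beta(u)+\kappa A(u)<0 .
\]
This contradicts \eqref{kappa}.
\end{proof}

\subsection{The stack and its good moduli space}

Fix $(n,V,d,r)$ and $0<\delta_0\le1$. Consider the triples with these invariants, with $rB$ and $r\Delta$ integral, and with $\delta\ge\delta_0$. Their usual stability threshold is at least $\theta\delta_0$, so they are bounded (\cite{Jia}; see \cite[\S2]{LXZ} for pairs). Fix $m$ such that $mL$ gives a projectively normal embedding of each of them.

Let $H$ be the open part of the finitely many relevant Hilbert schemes where $X$ is a normal variety, embedded by a complete linear system without higher cohomology. Let
\[
P\subset H\times\mathrm{Chow}\times\mathrm{Chow}
\]
be the set of $(X,rB,r\Delta)$ of the relevant degrees with $\mathcal O(1)\sim-m(K_X+B+\Delta)$. It is constructible. It is stable under specialisation because the fibres are normal and irreducible, so it is closed.

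Our triples form a subset $U(\delta_0)\subset P$, which is constructible by Proposition \ref{finite}. It is stable under generisation, by inversion of adjunction and by \eqref{kappa} in situation (a). So it is open in $P$.

Let $Z$ be the image of $U(1)$ under the proper map $P\to H\times\mathrm{Chow}$ which forgets $\Delta$. By Theorem \ref{criterion}, $Z$ parametrises exactly the embedded members of $\cK$, and $U(1)$ is its full preimage. Hence $Z$ is locally closed. We replace $Z$ by its seminormalisation and put $\cM=[Z/\mathrm{PGL}]$.

Varieties of Fano type have $H^1(\mathcal O)=H^2(\mathcal O)=0$ and torsion-free Picard groups. So in any family, $mL$ is a uniquely determined line bundle, \'etale locally on the base. Thus $\cM$ represents the stated functor and does not depend on $m$.

The next proposition is the equality case of Theorem \ref{compare}.

\begin{Prop}\label{equality}
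Consider situation \textup{(a)} or \textup{(b)}, with all fibres in $U(1)$ and with $b=0$. In \textup{(a)}, assume that $v$ comes from a test configuration with central fibre in $\cK$. Then $w$ is trivial or special, and $\beta(w)=0$. Moreover, for $p\in\{0,1,m\}$ and $k\gg0$, the filtration $F$ on $E_{p,k}$ equals
\[
\tilde w(\sigma):=w(\dv\sigma+p\Delta_0)+pA(w)+kc .
\]
\end{Prop}

\begin{proof}
Theorem \ref{compare} gives $\beta(w)=0$, $S(F)=S(w)+c$, and $e_{p,k}\to0$ for all $p$ divisible by $m$.

\emph{Step 1: $F\ge\tilde w$ if $p$ is as in Lemma \ref{ext} and $k>p$.} Given $\sigma$, put $g=\sigma^ms^{mp}\in R_l$, where $l=m(k-p)$. Fix $g_1\in R_{l_1}$ as in the definition of $\gamma$. Lemma \ref{strict} gives $h\in R_{\varepsilon jl}$ with $F(g^jh)\ge\tilde w(g^jh)-o(j)$. With $\varepsilon'=\varepsilon(k-p)/p$, apply Lemma \ref{ext} to $\sigma$ and
\[
\sigma^{1-1/p}\,(g^jh)^{1/(mpj)}\,g_1^{(1-\varepsilon')/l_1}.
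\]
The relevant boundary is $B_0+\Delta_0+\frac{\varepsilon'}{\deg h}\dv h+\frac{1-\varepsilon'}{l_1}\dv g_1$. It is klt for small $\varepsilon$, independently of $h$, because alpha invariants of klt pairs are positive. Let $j\to\infty$, then $\varepsilon\to0$, and then $F(g_1)/l_1\to\gamma=A(w)+c$. This gives $F(\sigma)\ge\tilde w(\sigma)$.

\emph{Step 2: equality holds in Step 1.} Suppose $F(\sigma)=\tilde w(\sigma)+\eta$ with $\eta>0$. Taking a power, we may assume $m\mid p$. By Step 1, $F\ge\tilde w$ on $E_{2p,k+l}$, and $F\ge\tilde w+\eta$ on the subspace $\sigma E_{p,l}$. The relative dimension of this subspace tends to $1$. Also $\tilde w(\tau)\ge F(\tau s^{2p})+2p\gamma$ for every $\tau\in E_{2p,k+l}$. Hence $\liminf_le_{2p,l}\ge\eta/2p$, a contradiction.

\emph{Step 3: $p=0$.} The filtration $F$ is $\Z$-valued on the spaces $E_{1,k}$. So $w$ is $\Z$-valued and $mc\in\Z$. By Proposition \ref{special}, $w$ is trivial or special. By Corollary \ref{preserve}, the test configuration of $F_w+c$ has its central fibre in $U(1)$. In particular $m$ times its polarisation is Cartier.

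Consider two Cohen--Macaulay polarised models of one variety over a discrete valuation ring. The relative index of their lattices $\det R\Gamma(k\cL)$ is a polynomial $Q(k)$, by the Knudsen--Mumford expansion. By duality, the relative index for $K+k\cL$ is $(-1)^{n+1}Q(-k)$.

For $k\gg0$, the numbers $\wt_F(R_k)$ and $\wt_F(E_{1,k})$ are such a pair of indices. The models are $\cX$ and $\cX'$ in (b), and the trivial and the given test configuration in (a). The same holds for $\tilde w$, using the test configuration of $F_w+c$. Here $E_{1,k}=H^0(X_0,K_{X_0}+kL)$ for $k\gg0$, since $\cX$ is Cohen--Macaulay.

The two total weights on $E_{1,k}$ agree by Step 2. Hence so do the two total weights on $R_k$. As $F\le\tilde w$ on $R_k$, the filtrations are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\textup{(1)} and \textup{(2)}]
Part (1) is contained in Theorem \ref{criterion}.

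By \cite[Theorem A]{AHLH}, a finite type stack with affine diagonal in characteristic zero has a separated good moduli space if it is $\Theta$-reductive and S-complete. We check this for $[Z/\mathrm{GL}]$, which has the same good quotient. Let $O$ be a discrete valuation ring, essentially of finite type over $\C$, with uniformiser $t$. We must extend over the origin any family on the complement of the origin in
\[
[\Spec O[x]/\mathbb G_m]\quad\text{or}\quad[\Spec (O[x,y]/(xy-t))/\mathbb G_m].
\]
By flat descent we may extend $O$. So we may assume that it is the local ring of a curve over an algebraically closed field, and that the generic fibre has an auxiliary divisor with $r\Delta$ integral. By (1), taking closures of $\Delta$ gives families of triples.

The first case is situation (a). Here $b=0$, because Futaki invariants of a K-semistable pair vanish. The second case is situation (b). Here $b=0$ by \eqref{kappa}, applied in both directions.

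As in \cite{ABHLX}, the $\sE_{p,k}$ extend uniquely to vector bundles over the origin. Their fibres there are the $\gr_FE_{p,k}$, up to a shift of grading. By Proposition \ref{equality}, $\gr_FR$ is finitely generated. Taking $\operatorname{Proj}$ therefore gives a flat polarised extension, whose fibre at the origin is the degeneration $Y_0$ of $X_0$ by $w$.

We claim that the closure of $B$ does not contain $Y_0$. The restriction of $\mathcal O(m(K+B))$ to $Y_0$ is the sheaf associated with $\bigoplus_k\gr_FE_{m,k}$. By Proposition \ref{equality}, this module is torsion free in large degrees, and $\sigma^m\ne0$ in it for $0\ne\sigma\in\gr_FE_{1,k}$ with $k\gg0$. So the $m$-th power of a lift of $\sigma$ is nonzero at the generic point of $Y_0$. As it vanishes along $B$, the claim follows.

Hence $B$ extends as a family of cycles, and its fibre at the origin is the degeneration of $B_0$. The resulting pair belongs to $\cK$ by Corollary \ref{preserve}. This proves that a separated good moduli space $M$ exists.

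Every point of $\cM$ degenerates to a closed point by a test configuration, which has $\DF=0$. So K-polystable points are closed. Conversely, consider a test configuration of a member of $\cK$ with $\DF=0$. Its central fibre is reduced. By \eqref{Mab} and Lemma \ref{strict}(2), all the $F_{v_j}+c_j$ coincide and $\beta(v_j)=0$. So the test configuration is trivial or comes from a special valuation, and its central fibre lies in $\cK$ by Corollary \ref{preserve}. If the point is closed, the test configuration factors through its residual gerbe, and is therefore a product.
\end{proof}

\subsection{Properness}

We use a variant of Langton's method; compare \cite{BHLX}. Let $O$ be the local ring of a point on a smooth complex curve, with fraction field $K$. Take a member of $\cK$ over $K$. We show that it has a K-semistable limit in $\cK$ after a finite extension of $K$.

Choose $\Delta$ with $r\Delta$ integral. By \cite[Theorem 1.8]{LXZ}, $(X,B+\Delta)$ becomes a K-semistable log Fano pair after adding a suitable multiple of a general member of $|L|_\Q$. By properness of the log Fano K-moduli \cite[Theorem 1.3]{LXZ}, it then has a klt log Fano limit. So our triple has a model with special fibre in $U=U(\delta_0)$, for some $\delta_0>0$.

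\begin{Lem}
Among the models with special fibre in $U$, over all finite extensions of $O$, the CM degree divided by the ramification index attains a minimum.
\end{Lem}

\begin{proof}
Let $x\in U(K)$ be our point and let $G=\mathrm{GL}$. Cover $U$ by finitely many affine open sets $U_i$, on which a fixed power of $\lCM$ has generators $e_i$. Fix a nonzero vector $e$ in its fibre at $x$. Let $G_i\subset G_K$ be the open set where $gx\in U_i$, and define a unit $h$ on $G_i$ by $ge=h(g)e_i$.

Up to a positive factor and an additive constant, the numbers to be minimised are the $\ord h(g)$. Here $g\in G_i(K')$ is such that $gx$ extends to an $O'$-point of $U_i$, and $\ord t=1$. It suffices to treat one $i$ for which such $g$ exist.

Let $\mathcal A\subset K(G)$ be the $O$-algebra generated by the pull-backs of the functions on $U_i$. Then $h$ is integral over $\mathcal A\otimes K$. Otherwise some divisorial valuation of $K(G)/K$ is nonnegative on $\mathcal A$ and negative on $h$. It defines a model of the constant family with fibre $x$ whose CM degree is smaller than that of the constant model. This contradicts \eqref{kappa}, because $\delta(x)\ge1$.

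Let $W$ be the normalisation of $\Spec\mathcal A$ in $\operatorname{Frac}(\mathcal A)(h)$. It is finite over $\Spec\mathcal A$, and $h$ is regular on $W_K$. Each $g$ as above gives an $O'$-point of $W$. Let $a/q$ be the minimum of $\ord_E(h)/\ord_E(t)$ over the components $E$ of the special fibre of $W$. Then $h^q/t^a$ is regular on $W$, so $\ord h(g)\ge a/q$.

This function is a unit at some closed point of the special fibre. A curve through that point which meets a dense open subset of the image of $G_i\to W_K$ gives a $g$ with equality.
\end{proof}

Take a minimising model, and suppose that its special fibre has $\delta<1$. By Propositions \ref{finite} and \ref{special}, this threshold is attained by a special valuation $u$, and $\beta(u)<0$. Its degeneration lies in $U$ by Corollary \ref{preserve}. Then Lemma \ref{modify} contradicts minimality. So the special fibre belongs to $\cK$, and $M$ is proper.

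\subsection{Projectivity}

Futaki invariants of members of $\cK$ vanish, and the stabilisers have boundedly many components. So a power of $\lCM$ descends to $M$ \cite[Theorem 10.3]{Alp}. Every curve in $M$ lifts to $\cM$ after a finite cover. Hence $\lCM$ is nef, by Theorem \ref{compare} in situation (c).

By the Nakai--Moishezon criterion for algebraic spaces \cite{Kol1}, it remains to show that $\lCM$ has positive volume on each irreducible subspace $W\subset M$ of positive dimension. The use of Harder--Narasimhan filtrations and of twists follows \cite{CP,XZ}. Since $\Delta$ is not part of the moduli data, we bound the slopes of the bundles $\sE_{p,k}$ with $p>0$ in place of those of $\sR_k$.

Choose a smooth projective $W'$, generically finite over $W$. We may assume that a dense open subset $W^\circ$ carries a family of K-polystable pairs, with a fibrewise maximal torus $T$ and an invariant auxiliary divisor. Fix a general point $z\in W^\circ$. We shall show that the Seshadri constant of $\lCM$ at $z$ is positive, which suffices. Below, $C_1$ denotes constants which may change, but which do not depend on the curve through $z$.

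\emph{Step 1: twisting.} Let $(C,0)\to(W',z)$ be a nonconstant map from a smooth projective curve. After a finite cover, the family extends over $C$ with fibres in $\cK$.

The extension can be made $T$-equivariant. Indeed, take a cocharacter which separates the weights of $R_m$, and apply $\Theta$-reductivity to its product configuration at each of the finitely many added points. This gives a model which is equivariant for the cocharacter. Its lattice $\sR_m$ is then $T$-stable.

We are now in situation (c). Theorem \ref{compare}, Proposition \ref{uniform} for $F_w$, and \eqref{JT} give
\[
J_T(F)\le C_1b,\qquad\limsup_ke_{m,k}\le b .
\]
Twisting the family by a $T$-torsor on $C$ replaces $F$ by an arbitrary integral twist, and does not change $b$. So we may assume $J(F)\le C_1(b+1)$.

We also twist $\cL$ by a line bundle from $C$, so that $-1<\Lambda(F)\le0$. This shifts $F$ on $E_{p,k}$ by a constant times $k$. It affects neither Lemma \ref{ext} nor the numbers $e_{p,k}$.

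Fix $k_0>m$, large in terms of the family over $W^\circ$, so that in particular $\sE_{1,k_0-m}\ne0$. Fix $(p,k)$ with $p$ as in Lemma \ref{ext} and $k\ge pk_0$. We claim that
\begin{equation}\label{slopes}
\text{all slopes of }\sE_{p,k}\text{ have absolute value at most }C_1(b+1).
\end{equation}

\emph{Step 2: the lower bound.} Let $\alpha$ be the alpha invariant of the fixed log Fano pair over $z$. Take a rational $u$ with $0<u<\min\{1,\alpha p/k\}$. Suppose that $\lambda<\Lambda(F)$ and $\lct(\mathfrak a^\lambda_\bullet)\le k/p$. A valuation $w'$ which computes this threshold satisfies $w'(\mathfrak a^\lambda_\bullet)>u\Lambda(w')$. So the subspace of $R_l$ given by \eqref{tail} meets $F^{l\lambda}R_l$ trivially. This gives $J(F)\ge u^n(\Lambda(F)-\lambda)$.

Hence there is $g\in R_l$ with $F(g)/l\ge-C_1(b+1)$ such that $(X_0,B_0+\Delta_0+\frac k{pl}\dv g)$ is klt. Applying Lemma \ref{ext} to $\sigma$ and $\sigma^{1-1/p}g^{k/(pl)}$ gives
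\[
F\ge-kC_1(b+1)\quad\text{on }E_{p,k}.
\]
Here the constant depends on $(p,k)$ only through $k/p$.

\emph{Step 3: the upper bound.} For large $q$ divisible by $m$, put $p'=2qp$, $l=2q(k-p)$ and $a=(m-1)/p'$. Let $\tau\in E_{2qp,2qk}$. Apply Lemma \ref{ext} to $\tau s^{p'-m}$ and $\tau^a(\tau s^{p'})^{1-a}g_1^{1/l_1}$, with $g_1\in R_{l_1}$ as in the definition of $\gamma$. Since $F\le0$ on $R$ and $\gamma\le0$, we get
\[
F(\tau s^{p'-m})-F(\tau s^{p'})-m\gamma\ge aF(\tau).
\]
Sum this over a basis adapted to both $F(\tau)$ and $F(\tau s^{p'})$. Using \eqref{excess} on the quotient of $E_{m,l+m}$ by $s^{p'-m}E_{2qp,2qk}$, we obtain
\[
a\wt_F(E_{2qp,2qk})\le mN_l\,e_{m,l}.
\]
Hence $\wt_F(E_{2qp,2qk})\le C_1(b+1)q^{n+1}$ for large $q$.

Now let $\sigma\in E_{p,k}$ have $F(\sigma)\ge0$. By Step 2, all weights on $E_{2qp,2qk}$ are at least $-qC_1(b+1)$. On the subspace $\sigma^qE_{qp,qk}$ they are at least $qF(\sigma)-qC_1(b+1)$. This subspace has dimension at least $N_{qm}$, and the whole space has dimension at most $N_{2qk}$. Thus $F(\sigma)\le C_1(b+1)$, which proves \eqref{slopes}.

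\emph{Step 4: degrees of functions.} Consider the multiplication maps
\[
\operatorname{Sym}^iE_{m,mk_0}\otimes\operatorname{Sym}^jE_{m,mk_0+m}\to E_{m(i+j),\,m(i+j)k_0+mj},\qquad\operatorname{Sym}^mE_{1,k_0}\to E_{m,mk_0},
\]
for $i+j$ up to a large bound. We may assume that these finitely many spaces commute with base change over $W^\circ$.

These maps determine $(X,B,L)$. The first ones give the closure of the image of $X_{\mathrm{reg}}$ in a product of two projective spaces. On this closure $\mathcal O(-1,1)$ is the pull-back of $mL$, so we recover $(X,L)$. The fixed divisor of the image of the last map is $mB$.

The maps form a point of a representation $\mathbb V$ of a product $G$ of general linear groups. Let $Y\subset\mathbb V$ be the closure of the union of the orbits which occur over $W^\circ$. By the previous paragraph, a rational function $\varphi$ on $W$ defines an invariant rational function $P/Q$ on $Y$, with $P,Q\in\C[\mathbb V]$. Dualising the $G$-span of $(P,Q)$ gives equivariant polynomial maps $\mathbf P,\mathbf Q$ from $\mathbb V$ to a representation $\mathbb V'$, with $\mathbf P=\varphi\mathbf Q$ on $Y$.

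We do this for a transcendence basis $\varphi_1,\varphi_2,\dots$ of $\C(W)$. As $z$ is general, the $\varphi_i$ are local coordinates at $z$, and no $\mathbf Q_i$ vanishes there.

Over $C$, the maps $\mathbf P_i$ and $\mathbf Q_i$ give proportional sections of the bundle associated with $\mathbb V'$. They lie in a line subbundle of degree at least $\deg(\varphi_i|_C)$. The associated bundle is a sum of direct summands of fixed tensor constructions in the $\sE_{p,k}$ and their duals. So \eqref{slopes} gives $\deg(\varphi_i|_C)\le C_1(b+1)$.

Applying this to covers of $C$ of large degree gives $\deg(\varphi_i|_C)\le C_1b$. Therefore $\operatorname{mult}_z\Gamma\le C_1\,\lCM\cdot\Gamma$ for every irreducible curve $\Gamma\subset W'$ through $z$. This completes the proof of Theorem \ref{main}. \qed

\subsection{Constant scalar curvature metrics and optimality}

\begin{proof}[Proof of Theorem \ref{B}]
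Let $X$ be smooth and $B=0$, and assume \eqref{star}. A cscK metric implies K-polystability \cite{BDL}.

For the converse we use C.~Li's theorem \cite{Li1}. It says that a cscK metric exists if, for some $\varepsilon>0$, we have $\Mab\ge\varepsilon J_T$ on all $T$-equivariant models. A model is a test configuration with no positivity assumption on $\cL$. We may take $\cX$ smooth, and make $\cL$ big by adding fibres. Then $\Mab$ is given by the same intersection formula, with $\cL^n$ replaced by the positive product $\langle\cL^n\rangle$ \cite[Theorem 1.1]{Li2}.

The degree of $\langle\cL^n\rangle$ on a prime divisor is the restricted volume, and its degree on $\cL$ is the volume \cite{BFJ}. So the equality in \eqref{Mab} still holds, with $m_j\ge0$ and $\sum m_j=1$. Since $A(v_j)+c_j\ge\gamma(F)$, Proposition \ref{uniform} gives the required inequality. Thus K-polystability is equivalent to the existence of a cscK metric.

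Next we show that one choice of $(d,r)$ serves for all the manifolds in the theorem. They are bounded, by Matsusaka's theorem. By Noetherian induction, it suffices to treat a dense open subset of an irreducible smooth family in which they are dense.

Put $c_0=\frac{n\mu}{n+1}$, and take a general $H\in|qL|$ for a uniform large $q$. By Theorem \ref{criterion}, each of our manifolds is of Fano type and $(X,\frac{c_0}qH)$ has a $\Q$-complement. By \cite{Bir} it has one of bounded index. So there is an lc pair $(X,\Delta^+)$ with $N(K_X+\Delta^++c_0L)\sim0$, for a uniform $N$.

After a generically finite base change and shrinking, the pairs $(X,(1-\varepsilon)\Delta^+)$ form a family of log Fano pairs with a fibrewise log resolution. As in Proposition \ref{finite}, \cite[Theorem 1.8]{HMX} shows that all the numbers $h^0(iK_X+jL)$ are constant in this family. So one $(d,r)$ serves for all its fibres.

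After rescaling $L$, the smooth members with the given Hilbert polynomial form an open substack of $\cM$. Its complement has closed image in $M$. The remaining open subset of $M$ parametrises exactly our cscK manifolds. The seminormalisation of its closure is the required compactification. It does not depend on $(d,r)$, because enlarging these gives an injective morphism of projective moduli spaces.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $Y=E^{n-1}$ for an elliptic curve $E$, with the product polarisation $H$. Let $X=\PP(\mathcal O\oplus H)$, with negative section $D_0$ and positive section $D_\infty$. For small rational $\varepsilon>0$ put $L=D_\infty-\varepsilon D_0$ and $\kappa=(1-\varepsilon^{n+1})/(1-\varepsilon)$.

In the momentum construction \cite{HS} over the flat base $Y$, a profile $\phi$ on $[\varepsilon,1]$ has scalar curvature proportional to $\tau^{1-n}(\tau^{n-1}\phi)''$. This is constant for
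\[
\tau^{n-1}\phi(\tau)=\frac{\varepsilon^{n-1}}{\kappa-(n+1)\varepsilon^n}\big(1+\kappa(\tau-1)-\tau^{n+1}\big).
\]
This profile vanishes at both ends and is positive in between. It satisfies $\phi'(\varepsilon)=1$ and
\[
a:=-\phi'(1)=\varepsilon^{n-1}\frac{n+1-\kappa}{\kappa-(n+1)\varepsilon^n}\in(0,1)\cap\Q .
\]
So it defines a cscK metric in $c_1(L)$ which is smooth along $D_0$ and has cone angle $2\pi a$ along $D_\infty$. The existence of a conical cscK metric implies log K-polystability \cite{AHZ}. Hence $(X,B,L)$ is K-polystable for $B=(1-a)D_\infty$.

We have $-(K_X+B)-aL\sim_\Q(1+a\varepsilon)D_0$, and
\[
\frac\mu a=\frac{1+\varepsilon^{n-1}/a}{1-\varepsilon^n}\longrightarrow\frac{n+1}n\qquad(\varepsilon\to0).
\]
So $-(K_X+B)-c\mu L$ is big for small $\varepsilon$.

Now let $E$ vary over a punctured curve with $j(E)\to\infty$. The monodromy on $H^1(X,\Q)$ has infinite order. Suppose that a normal projective limit exists after base change. Cutting by $n-1$ general hyperplanes gives a family of curves which is smooth across the puncture. By the Lefschetz theorem, $H^1(X,\Q)$ injects into their cohomology. So the monodromy is trivial after this base change, a contradiction.
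\end{proof}

Theorems \ref{main} and \ref{sharp} together give Theorem \ref{A}.

\section{For future}

We list three problems which the arguments above leave open.

\begin{Ques}
For $d>0$, is the compactification of Theorem \ref{B} homeomorphic to the Gromov--Hausdorff compactification of the space of cscK metrics, with complex structures and polarisations remembered?
\end{Ques}

For $d=0$ this is the topological part of \cite{Oda,LWX}. Our construction is algebraic and gives no control on the metrics.

\begin{Ques}
What happens in the borderline case $d=1/n$, where the class in \eqref{star} is effective but not big?
\end{Ques}

Neither Theorem \ref{main} nor Theorem \ref{sharp} covers this case. The positivity of $\theta$ was used for boundedness, and in Theorem \ref{criterion} and Proposition \ref{special}.

\begin{Ques}
Can the constant $\frac n{n+1}$ be lowered if one assumes that $B=0$, or that $X$ is a Fano manifold?
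\end{Ques}

The examples in Theorem \ref{sharp} have $B\ne0$ and are not rationally connected.

\begin{thebibliography}{ABHLX}
\small
\bibitem[Alp]{Alp} J.~Alper, Good moduli spaces for Artin stacks, Ann. Inst. Fourier 63 (2013).
\bibitem[ABHLX]{ABHLX} J.~Alper, H.~Blum, D.~Halpern-Leistner, C.~Xu, Reductivity of the automorphism group of K-polystable Fano varieties, Invent. Math. 222 (2020).
\bibitem[AHLH]{AHLH} J.~Alper, D.~Halpern-Leistner, J.~Heinloth, Existence of moduli spaces for algebraic stacks, Invent. Math. 234 (2023).
\bibitem[AHZ]{AHZ} T.~Aoi, Y.~Hashimoto, K.~Zheng, On uniform log K-stability for constant scalar curvature K\"ahler cone metrics, arXiv:2110.02518.
\bibitem[Aps]{Aps} D.~Apsley, Positivity of the CM line bundle on weighted K-moduli spaces, arXiv:2612.37453.
\bibitem[BDL]{BDL} R.~Berman, T.~Darvas, C.~H.~Lu, Regularity of weak minimizers of the K-energy and applications to properness and K-stability, Ann. Sci. \'ENS 53 (2020).
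\bibitem[BP]{BP} B.~Berndtsson, M.~P\u aun, Bergman kernels and subadjunction, arXiv:1002.4145.
\bibitem[Bir]{Bir} C.~Birkar, Anti-pluricanonical systems on Fano varieties, Ann. of Math. 190 (2019).
\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).
\bibitem[BHLX]{BHLX} H.~Blum, D.~Halpern-Leistner, Y.~Liu, C.~Xu, On properness of K-moduli spaces and optimal degenerations of Fano varieties, Selecta Math. 27 (2021).
\bibitem[BlJ]{BlJ} H.~Blum, M.~Jonsson, Thresholds, valuations, and K-stability, Adv. Math. 365 (2020).
\bibitem[BLX]{BLX} H.~Blum, Y.~Liu, C.~Xu, Openness of K-semistability for Fano varieties, Duke Math. J. 171 (2022).
\bibitem[BLZ]{BLZ} H.~Blum, Y.~Liu, C.~Zhou, Optimal destabilization of K-unstable Fano varieties via stability thresholds, Geom. Topol. 26 (2022).
\bibitem[BX]{BX} H.~Blum, C.~Xu, Uniqueness of K-polystable degenerations of Fano varieties, Ann. of Math. 190 (2019).
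\bibitem[BFJ]{BFJ} S.~Boucksom, C.~Favre, M.~Jonsson, Differentiability of volumes of divisors and a problem of Teissier, J. Algebraic Geom. 18 (2009).
\bibitem[BHJ]{BHJ} S.~Boucksom, T.~Hisamoto, M.~Jonsson, Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs, Ann. Inst. Fourier 67 (2017).
\bibitem[BoJ]{BoJ} S.~Boucksom, M.~Jonsson, A non-Archimedean approach to K-stability, II: divisorial stability and openness, arXiv:2206.09492.
\bibitem[CP]{CP} G.~Codogni, Z.~Patakfalvi, Positivity of the CM line bundle for families of K-stable klt Fano varieties, Invent. Math. 223 (2021).
\bibitem[Der1]{Der1} R.~Dervan, Alpha invariants and K-stability for general polarizations of Fano varieties, Int. Math. Res. Not. (2015).
\bibitem[Der2]{Der2} R.~Dervan, The constant scalar curvature K\"ahler condition is very general, arXiv:2504.15195.
\bibitem[DL]{DL} R.~Dervan, E.~Legendre, Valuative stability of polarised varieties, Math. Ann. 385 (2023).
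\bibitem[DN]{DN} R.~Dervan, P.~Naumann, Moduli of polarised manifolds via canonical K\"ahler metrics, arXiv:1810.02576.
\bibitem[FS]{FS} A.~Fujiki, G.~Schumacher, The moduli space of extremal compact K\"ahler manifolds and generalized Weil--Petersson metrics, Publ. RIMS 26 (1990).
\bibitem[Fuj]{Fuj} K.~Fujita, A valuative criterion for uniform K-stability of $\Q$-Fano varieties, J. Reine Angew. Math. 751 (2019).
\bibitem[HMX]{HMX} C.~Hacon, J.~McKernan, C.~Xu, On the birational automorphisms of varieties of general type, Ann. of Math. 177 (2013).
\bibitem[Hat]{Hat} M.~Hattori, Minimizing CM degree and specially K-stable varieties, arXiv:2211.03108.
\bibitem[HS]{HS} A.~Hwang, M.~Singer, A momentum construction for circle-invariant K\"ahler metrics, Trans. Amer. Math. Soc. 354 (2002).
\bibitem[Jia]{Jia} C.~Jiang, Boundedness of $\Q$-Fano varieties with degrees and alpha-invariants bounded from below, Ann. Sci. \'ENS 53 (2020).
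\bibitem[Kol1]{Kol1} J.~Koll\'ar, Projectivity of complete moduli, J. Differential Geom. 32 (1990).
\bibitem[Kol2]{Kol2} J.~Koll\'ar, Shafarevich maps and automorphic forms, Princeton University Press, 1995.
\bibitem[Li1]{Li1} C.~Li, Geodesic rays and stability in the cscK problem, Ann. Sci. \'ENS 55 (2022).
\bibitem[Li2]{Li2} C.~Li, K-stability and Fujita approximation, arXiv:2102.09457.
\bibitem[LWX]{LWX} C.~Li, X.~Wang, C.~Xu, On the proper moduli spaces of smoothable K\"ahler--Einstein Fano varieties, Duke Math. J. 168 (2019).
\bibitem[LX]{LX} C.~Li, C.~Xu, Stability of valuations: higher rational rank, Peking Math. J. 1 (2018).
\bibitem[LXZ]{LXZ} Y.~Liu, C.~Xu, Z.~Zhuang, Finite generation for valuations computing stability thresholds and applications to K-stability, Ann. of Math. 196 (2022).
\bibitem[Oda]{Oda} Y.~Odaka, Compact moduli spaces of K\"ahler--Einstein Fano varieties, Publ. RIMS 51 (2015).
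\bibitem[ST]{ST} L.~M.~Sektnan, C.~Tipler, Analytic K-semistability and local wall-crossing, arXiv:2212.08383.
\bibitem[Tru]{Tru} A.~Trusiani, A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations, arXiv:2605.30063.
\bibitem[Vie]{Vie} E.~Viehweg, Quasi-projective moduli for polarized manifolds, Springer, 1995.
\bibitem[Xu]{Xu} C.~Xu, A minimizing valuation is quasi-monomial, Ann. of Math. 191 (2020).
\bibitem[XZ]{XZ} C.~Xu, Z.~Zhuang, On positivity of the CM line bundle on K-moduli spaces, Ann. of Math. 192 (2020).
\bibitem[ZZ]{ZZ} J.~Zhang, K.~Zhou, On the geometry of non-collapsed polarized cscK surfaces, arXiv:2606.02816.
\bibitem[ZhZh]{ZhZh} B.~Zhou, X.~Zhu, Relative K-stability and modified K-energy on toric manifolds, Adv. Math. 219 (2008).
\end{thebibliography}

\end{document}
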